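\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\law}{law}

\begin{document}

\title[Restriction in higher codimension]{$L^p$-$L^2$ Fourier restriction for well-curved submanifolds of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Stein--Tomas restriction theorem, in the optimal range up to the endpoint, for every smooth submanifold of Euclidean space whose second fundamental form is semistable. This curvature condition is also necessary.
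\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth $n$-dimensional submanifold of $\R^{n+m}$, where $n,m\ge1$, with surface measure $\sigma$. Let $d\mu=\chi\,d\sigma$, with $0\le\chi\in C_0^\infty(S)$. By duality, the $L^p$-$L^2$ Fourier restriction problem asks for which $q=p'$ one has
\begin{equation}\label{ST}
\|\widehat{g\,d\mu}\|_{L^q(\R^{n+m})}\le C\|g\|_{L^2(\mu)}.
\end{equation}
If $\chi\neq0$, Knapp's example forces $q\ge 2+4m/n$. For hypersurfaces, this range is attained when the Gaussian curvature does not vanish, by the theorem of Stein and Tomas \cite{St,To}, and only then \cite{IL}. The purpose of this article is to determine the corresponding condition for $m>1$.

Locally, $S$ is the graph of a smooth map $P:\R^n\to\R^m$. Its second fundamental form is represented by
\[
Q_\xi(t,a,b):=t\cdot D^2P(\xi)(a,b),\qquad t\in\R^m,\ a,b\in\R^n.
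\]
A trilinear form $Q$ of this kind is \emph{semistable} if $0$ is not in the closure of its orbit under $SL(m,\R)\times SL(n,\R)$.

\begin{thm}\label{main}
The following are equivalent.
\begin{itemize}
\item[(a)] Estimate \eqref{ST} holds for every $\chi$ and every $q>2+4m/n$.
\item[(b)] The second fundamental form of $S$ is semistable at every point.
\end{itemize}
\end{thm}

Condition (b) requires $m\le n(n+1)/2$. In this range it says that the affine surface measure constructed by Gressman \cite{Gr} has a nowhere vanishing density. Such manifolds are called \emph{well-curved} in \cite{DMV}.

We shall deduce Theorem \ref{main} from an estimate which does not assume semistability. Call numbers $\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_m\ge0$ a \emph{weight} for $Q$ if there are bases $(e_i)$ of $\R^n$ and $(g_k)$ of $\R^m$ such that
\begin{equation}\label{weight}
\beta_k\le\alpha_i+\alpha_j\qquad\text{whenever}\quad Q(g_k,e_i,e_j)\neq0 .
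\end{equation}
Let $\tau(Q)$ be the least number such that $\sum_k\beta_k\le\tau(Q)\sum_i\alpha_i$ for all weights, and put $\tau(Q)=\infty$ if there is no such number. Then $\tau(Q)\ge2m/n$, with equality exactly when $Q$ is semistable (Lemma \ref{HM}).

\begin{thm}\label{general}
Assume that the second fundamental form $Q$ of $S$ satisfies $\tau(Q)\le\tau<\infty$ at every point of $\supp\chi$. Then \eqref{ST} holds for all $q>2+2\tau$.
\end{thm}

The number $2+2\tau(Q)$ is the exponent which Knapp's examples impose on the osculating quadratic manifold. Thus terms of higher order never push the critical exponent above this value.

\medskip
In codimension two, Christ \cite{Ch} characterized the quadratic surfaces for which (a) holds, in terms of the roots of $\det Q(t,\cdot,\cdot)$. Dendrinos, Mustata and Vitturi \cite{DMV} identified his condition with well-curvedness. Mockenhaupt \cite{Mo} treated quadratic manifolds under integrability conditions on negative powers of this determinant. Further quadratic and homogeneous examples are studied in \cite{BL,Ba,DI}, and regular orbits associated with symmetric spaces in \cite{HHH}. The various nondegeneracy conditions for quadratic manifolds are compared in \cite{CLMP}. For general smooth manifolds, Greenleaf's theorem \cite{Gl} gives \eqref{ST} for $q\ge2+2m/\gamma$ if $\hat\mu$ decays uniformly to order $\gamma$. This yields the range in (a) only if $Q(t,\cdot,\cdot)$ is nondegenerate for every $t\ne0$.

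Under condition (b), the determinant may vanish identically. For instance, let $P(\xi)=\xi\wedge\xi+O(|\xi|^3)$ be any smooth map from $\Lambda^2\R^5=\R^{10}$ to $\Lambda^4\R^5=\R^5$. All the forms $Q_0(t,\cdot,\cdot)$, $t\neq0$, have rank $6$, which by Greenleaf's theorem gives $q\ge16/3$. But $Q_0$ is semistable (see Section \ref{app}), and Theorem \ref{main} gives the optimal range $q>4$ near the origin.

Two questions are not settled here. We do not treat the endpoint $q=2+4m/n$. Nor do we treat $m>n(n+1)/2$, where derivatives of order at least three determine the optimal exponent.

\medskip
The proof uses no sharp estimates for oscillatory integrals. We choose a random point at which the extension of $g$ is large, and then a random frequency, one digit at a time. At most scales, their joint distribution is nearly unchanged by two operations: resampling the frequency at a fixed point, and resampling the point along a fixed wave packet. The commutator of these operations is a translation, given by the second fundamental form. The resulting translation invariance imposes linear constraints which link any two frequency scales. A combinatorial inequality converts these constraints into the exponent $2+2\tau$.

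Several ideas are borrowed. Good scales are found by an entropy decrement argument, a device familiar from Tao's work \cite{Ta}. The principle that absence of entropy growth forces saturation along subspaces underlies Hochman's inverse theorem \cite{Ho}. The combinatorial inequality rests on a linear version of the Dyson--Kemperman transform; compare \cite{HLX}. Entropy has also been used recently in decoupling theory \cite{OR}. No results from these papers are needed below.

\medskip
\noindent{\bf Conventions:} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. From Section \ref{loc} on, there are three large integers $N,K,h$, chosen in this order. Constants may depend on $P,\Sigma,q$ (see Proposition \ref{local}) and $N$, but not on $K$, $h$ or the function $f$. By $o_h(1)$ we denote a quantity which tends to $0$ as $h\to\infty$ with $N,K$ fixed. By $o(1)$ we denote a quantity whose absolute value has $\limsup_{K\to\infty}\limsup_{h\to\infty}$ equal to $0$. Both are uniform in $f$. Logarithms are to base $K$. The orthogonal projection onto a subspace $V$ is $\pi_V$.

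\section{Knapp's examples, and reduction to a local estimate}

We first show that (a) implies (b) in Theorem \ref{main}. Suppose that $P(0)=0$, $DP(0)=0$, and that $Q_0$ is not semistable. By Lemma \ref{HM}, $Q_0$ has a weight with $\sum\beta_k>(2m/n)\sum\alpha_i$. Put $\alpha_i'=1+\ve\alpha_i$ and $\beta_k'=2+\ve\beta_k$, with $\ve>0$ so small that all $\beta'_k\le3$. In the coordinates given by the bases in \eqref{weight}, Taylor's formula shows that $|P_k(\xi)|\lesssim\delta^{\beta'_k}$ on the box $|\xi_i|\le\delta^{\alpha'_i}$. Take $\chi(0)>0$, test \eqref{ST} on this box, and let $\delta\to0$. This gives
\[
q\ge2+2\,\frac{\sum\beta_k'}{\sum\alpha_i'}>2+\frac{4m}{n},
\]
so that (a) fails. The converse implication follows from Theorem \ref{general} and Lemma \ref{HM}.

In proving Theorem \ref{general}, we may assume by a partition of unity that $\mu$ is a smooth density on the graph of $P\in C_0^\infty(\R^n;\R^m)$, supported above a compact set $\Sigma\subset[0,1)^n$ on which $\tau(Q_\xi)\le\tau$. Put
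\[
Ef(x,t):=\int e^{i(x\cdot\xi+t\cdot P(\xi))}f(\xi)\,d\xi,\qquad (x,t)\in\R^n\times\R^m .
\]

\begin{prop}\label{local}
Let $q>2+2\tau$ and $\ve>0$. Then for all $R\ge1$ and all $f$ supported in $\Sigma$,
\[
\|Ef\|_{L^q([0,R)^{n+m})}\le C_\ve R^\ve\|f\|_2 .
\]
\end{prop}

This implies Theorem \ref{general} by the usual argument of Tomas. By modulation of $f$, the proposition holds on every cube of side $R$. Fix $2+2\tau<q_0<q$. Convolution with $\hat\mu$ then has $L^{q_0'}\to L^{q_0}$ norm $O(R^{2\ve})$ between any two such cubes. Let $\phi$ be a smooth bump function. Decomposing into cubes and applying Fourier inversion to $\phi$, we see that convolution with $\phi(\cdot/R)\hat\mu$ has norm $O(R^{2\ve})$ from $L^{q_0'}(\R^{n+m})$ to $L^{q_0}(\R^{n+m})$.

Since $\tau<\infty$, we have $Q_\xi(t,\cdot,\cdot)\ne0$ for $t\neq0$ and $\xi\in\Sigma$. By van der Corput's lemma \cite[Chapter VIII]{St}, $\hat\mu$ decays to order $1/2$. So if $\phi$ is supported in an annulus, the same operator has $L^1\to L^\infty$ norm $O(R^{-1/2})$. For small $\ve$, the interpolated $L^{q'}\to L^q$ bounds are summable over dyadic $R$, and \eqref{ST} follows.

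The rest of the article is devoted to Proposition \ref{local}. We fix $f$ supported in $\Sigma$ with $\|f\|_2=1$.

\section{Localization to frequency cubes: The local masses}\label{loc}

Write $v_t(\xi):=\nabla(t\cdot P)(\xi)$, which is linear in $t$. A \emph{cube of level $\ell$} is a half-open $K$-adic cube $\theta\subset[0,1)^n$ of side $K^{-\ell}$. Its lower corner is $\xi_\theta$, and its \emph{children} are its subcubes of level $\ell+1$. With $w(x):=(1+|x|)^{-n-1}$ and $f_\theta:=f1_\theta$, define
\[
M^\ell g(x,t):=\int|Eg(x',t)|^2\,w\big(K^{-\ell}(x'-x)\big)\,dx',\qquad M_\theta:=M^\ell f_\theta .
\]
Let $M_\theta^+$ be the sum of the $M_{\theta'}$ over the children $\theta'$ of $\theta$. If $f_\theta\ne0$, then $M_\theta$ and $M^+_\theta$ are positive everywhere.

\begin{lemma}\label{transport}
Let $\theta$ have level $\ell$. Then $|Ef_\theta|^2\lesssim K^{-n\ell}M_\theta$. Moreover, $M_\theta(x,t)\sim M_\theta(x',t')$ if
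\[
|t-t'|\lesssim K^{2\ell}\quad\text{and}\quad |x+v_t(\xi_\theta)-x'-v_{t'}(\xi_\theta)|\lesssim K^\ell .
\]
\end{lemma}

\begin{proof}
Inserting a smooth cut-off adapted to $\theta$ and integrating by parts, we find that $Ef_\theta(\cdot,t)=Ef_\theta(\cdot,t')*k$, where
\[
|k(x)|\lesssim K^{-n\ell}w\big(K^{-\ell}(x+v_{t-t'}(\xi_\theta))\big).
\]
Hence $|Ef_\theta(\cdot,t)|^2\lesssim|Ef_\theta(\cdot,t')|^2*|k|$. The case $t=t'$ is the first claim. The second follows from $w*w\lesssim w$ and symmetry.
\end{proof}

We shall use the uncertainty principle in the following form.

\begin{lemma}\label{uncert}
Let $\theta$ have level $\ell$, let $\mathcal F$ be a set of children of $\theta$, and put $f_{\mathcal F}=\sum_{\theta'\in\mathcal F}f_{\theta'}$. Let $V\subset\R^n$ be a subspace such that each ball of radius $K^{-\ell-1}$ contains $\pi_V\xi_{\theta'}$ for only $O(1)$ cubes $\theta'\in\mathcal F$. Let $\Gamma$ be a $K^\ell$-separated set which lies within distance $O(K^{\ell+1})$ of $x$, and within distance $O(K^\ell)$ of a translate of $V$. Then
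\[
\sum_{z\in\Gamma}M^\ell f_{\mathcal F}(z,t)\lesssim K^{-\codim V}\sum_{\theta'\in\mathcal F}M_{\theta'}(x,t).
\]
\end{lemma}

\begin{proof}
The statement concerns only the Fourier supports of functions of $x$. We may therefore rescale and translate so that $\ell=0$ and $0\in\Gamma$. By convolving $w$ with a suitable Schwartz function, we find $\omega\sim w$ with $\hat\omega$ compactly supported. Let $\psi\ge0$ be a Schwartz function on $V$ with $\psi\ge1$ on a large ball and $\hat\psi$ supported in the unit ball. Put
\[
W(y):=\int_V\omega(y-u)\psi(u/K)\,du .
\]
Then $\sum_{z\in\Gamma}w(y-z)\lesssim W(y)$, and $\widehat W$ is supported where $|\pi_V\xi|\le1/K$. Hence each $Ef_{\theta'}(\cdot,t)$, $\theta'\in\mathcal F$, is orthogonal in $L^2(W)$ to all but $O(1)$ of the others. Together with Lemma \ref{transport}, this bounds our sum by a constant times
\[
\sum_{\theta'\in\mathcal F}\int|Ef_{\theta'}(\cdot,t)|^2\,W\lesssim K^{-n}\sum_{\theta'\in\mathcal F}\int|Ef_{\theta'}(\cdot,t)|^2\,\big(W*w(\cdot/K)\big).
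\]
Since $w*w(\cdot/K)\lesssim w(\cdot/K)$, we have $W*w(\cdot/K)\lesssim K^{\dim V}w(\cdot/K)$. As $|x|\lesssim K$, the lemma follows.
\end{proof}

\section{A random model: Reduction to an entropy estimate}\label{model}

We use Shannon entropy $H$ and mutual information $I$, to base $K$, and their standard properties \cite{CT}. We say that $B$ \emph{essentially determines} $A$ if $A$ takes $O(1)$ values for each value of $B$. In that case $H(A|B)=O(1/\ln K)=o(1)$. Gibbs' inequality will be used in the following form. If $p>0$ and $\sum_a p(a,b)\lesssim s(b)$, where the sum runs over the values of $A$ compatible with $B=b$, then
\begin{equation}\label{gibbs}
H(A|B)\le\EE\log\frac{s(B)}{p(A,B)}+o(1).
\end{equation}

Put $L:=Nh$ and $\theta_0:=[0,1)^n$. Let $\mathcal N$ be the sum of $M_{\theta_0}^{q/2}$ over the integer points of $[0,K^L)^{n+m}$. Let $(X,T)$ be a random integer point of this cube, with law $M_{\theta_0}^{q/2}/\mathcal N$. By Lemma \ref{transport} and the definition of entropy,
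\begin{equation}\label{logN}
\|Ef\|^q_{L^q([0,K^L)^{n+m})}\lesssim\mathcal N,\qquad \log\mathcal N=H(X,T)-\frac q2\,\nu,
\end{equation}
where $\nu:=-\EE\log M_{\theta_0}(X,T)$. By Plancherel's theorem, $\nu\ge-o(1)$.

Next we choose random cubes $\theta_0\supset\theta_1\supset\cdots$. Given $X,T$ and $\theta_\ell$, the child $\theta'$ is chosen as $\theta_{\ell+1}$ with probability $M_{\theta'}(X,T)/M^+_{\theta_\ell}(X,T)$. Let $\Xi_\ell$ be the corner of $\theta_\ell$, and let $\Xi:=\lim\Xi_\ell$. Each $\theta_\ell$ meets $\Sigma$, so $\Xi\in\Sigma$.

For $j\in\Z$ write $[y]_j:=K^j\lfloor K^{-j}y\rfloor$, coordinatewise, and put
\[
Y_\ell:=X+v_T(\Xi_\ell),\qquad Z(\ell,\rho,j):=\big(\Xi_\ell,[T]_\rho,[Y_\ell]_j\big).
\]
The following observation will be used repeatedly. For $\ell'\ge\ell$,
\begin{equation}\label{frame}
(\Xi_{\ell'},[T]_\rho)\ \text{ determines }\ Y_{\ell'}-Y_\ell\ \text{ up to an error }\ O(K^{\rho-\ell}).
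\end{equation}
We single out the variables
\[
Z_\ell:=Z(\ell,2\ell,\ell),\quad W_\ell:=Z(\ell,2\ell,\ell+1),\quad S_\rho:=Z\big(\lfloor\tfrac\rho2\rfloor+1,\rho+1,\lfloor\tfrac\rho2\rfloor+1\big),
\]
and the numbers
\[
c_\ell:=\EE\log\frac{M^+_{\theta_\ell}(X,T)}{M_{\theta_\ell}(X,T)},\qquad b_\rho:=H([T]_\rho\,|\,S_\rho)\qquad(\ell,\rho\ge0).
\]
One may think of $Z_\ell$ as the wave packet of width $K^\ell$ through $(X,T)$, and of $b_\rho$ as the entropy of one digit of $T$ along such a wave packet. Note that $0\le b_\rho\le m$, and that $b_\rho=0$ for $\rho\ge L$.

For each value of $W_\ell$ we fix a compatible value $(x_*,t_*)$ of $(X,T)$, the \emph{reference point}. By Lemma \ref{transport},
\begin{equation}\label{ref}
M_{\theta_\ell}(X,T)\sim M_{\theta_\ell}\big([Y_\ell]_\ell-v_{t_*}(\Xi_\ell),t_*\big),\qquad M_{\theta'}(X,T)\sim M_{\theta'}(x_*,t_*)
\end{equation}
for all cubes $\theta'\subset\theta_\ell$ of level $\ell+1$ or $\ell+2$.

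\begin{lemma}\label{book}
We have $c_\ell\ge-o(1)$, uniformly in $\ell$, and
\begin{align}
\sum_{\ell<L}c_\ell+I(\Xi_L;X,T)&\le\nu+o(1),\label{I}\\
H(X,T)&\le\nu+\sum_\rho b_\rho+o(1)\,h.\label{II}
\end{align}
\end{lemma}

\begin{proof}
Put $d_\ell:=H(\Xi_{\ell+1}|\Xi_\ell,X,T)$. By the choice of $\theta_{\ell+1}$, this is the expectation of $\log(M^+_{\theta_\ell}/M_{\theta_{\ell+1}})(X,T)$. Hence
\[
\nu=-\EE\log M_{\theta_L}(X,T)+\sum_{\ell<L}(c_\ell-d_\ell).
\]
We have $M_{\theta_L}(X,T)\sim M_{\theta_L}([Y_L]_L,0)$. The sum of $M_\theta(z,0)$ over all $\theta$ of level $L$ and all $z\in K^L\Z^n$ is $O(1)$. Since $[T]_{2L}=0$, inequality \eqref{gibbs} gives
\begin{equation}\label{tele}
\nu\ge H(Z_L)+\sum_{\ell<L}(c_\ell-d_\ell)-o(1).
\end{equation}
Now $H(Z_L)\ge H(\Xi_L)$ and $\sum_{\ell<L} d_\ell=H(\Xi_L|X,T)$, which proves \eqref{I}.

By \eqref{gibbs}, \eqref{ref} and Lemma \ref{uncert} with $V=\R^n$,
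\[
c_\ell\ge H(Z_\ell|W_\ell)-o(1)=H(Z_\ell)-H(W_\ell)-o(1).
\]
In particular $c_\ell\ge-o(1)$. By \eqref{frame}, $Z(\ell+1,2\ell,\ell+1)$ essentially determines $(\Xi_{\ell+1},W_\ell)$, and $W_\ell$ is a function of $(\Xi_\ell,X,T)$. The chain rule therefore gives
\[
H(Z_{\ell+1})+b_{2\ell+1}+b_{2\ell}=H\big(Z(\ell+1,2\ell,\ell+1)\big)\ge H(W_\ell)+d_\ell-o(1).
\]
Thus $c_\ell-d_\ell\ge H(Z_\ell)-H(Z_{\ell+1})-b_{2\ell}-b_{2\ell+1}-o(1)$, with errors $O(1/\ln K)$. Insert this into \eqref{tele}. Since $H(Z_0)=H(X,T)$, we obtain \eqref{II}.
\end{proof}

So far the curvature has played no role. It enters through the following estimate.

\begin{prop}\label{key}
We have $\ \sum_\rho b_\rho\le(\tau+o(1))\,\nu+(m+o(1))\,h$.
\end{prop}

This implies Proposition \ref{local}. Indeed, fix $N$. Since $q/2>1+\tau$, we deduce from \eqref{logN}, \eqref{II} and Proposition \ref{key} that $\log\mathcal N\le(m+1)h$, if $K$ is large enough and $h\ge h_0(N,K)$. Hence
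\[
\|Ef\|^q_{L^q([0,R)^{n+m})}\lesssim R^{(m+1)/N}\qquad\text{for } R=K^{Nh},\ h\ge h_0.
\]
The same then holds for all $R\ge1$, with a constant depending on $N$, and $N$ is arbitrary.

\section{Approximate translation invariance: An entropy decrement argument}

We first define the sets of popular values of time and frequency:
\begin{align*}
\cH'_\rho&:=\big\{t:\ \PP([T]_{\rho-1}=t\mid S_\rho)\ge K^{-3m}\big\},\\
\cH_\ell&:=\big\{\xi:\ \PP(\Xi_{\ell+2}=\xi\mid \Xi_\ell,\ X=x_*,\ T=t_*)\ge K^{-3n}\big\},
\end{align*}
where $(x_*,t_*)$ is the reference point of $W_\ell$. These random sets are functions of $S_\rho$ and $W_\ell$, respectively. The values omitted from them have total conditional probability at most $K^{-m}$ and $K^{-n}$, respectively. By \eqref{ref},
\begin{equation}\label{heavy}
\PP(\Xi_{\ell+2}=\xi\mid\Xi_\ell,X,T)\gtrsim K^{-3n}\qquad\text{for }\xi\in\cH_\ell .
\end{equation}
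A \emph{direction} of $\cH'_\rho$ is a unit vector $(t-t')/|t-t'|$ with $t,t'\in\cH'_\rho$ and $|t-t'|\ge K^\rho$. Directions of $\cH_\ell$ are defined in the same way, with $|\xi-\xi'|\ge K^{-\ell-1}$. We write $Q(t,a)\in\R^n$ for the vector representing the functional $Q(t,a,\cdot)$.

Let $1\le\ell<L$ and $2\ell\le\rho\le2L$. Let $\la$ be the conditional law of $Y_\ell$ given $G:=(\Xi_\ell,[T]_{\rho+1})$. Denote by $\cE(\ell,\rho)$ the event that
\begin{equation}\label{inv}
\la\Big(B\big(Y_\ell+s\,Q_\Xi(g,e),\,C_0K^j\big)\Big)\ge\frac12\,\la\big(B(Y_\ell,\sqrt n\,K^j)\big)
\end{equation}
for all directions $g$ of $\cH'_\rho$ and $e$ of $\cH_\ell$, all $j=\rho-\ell+k$ with $1\le k\le K$, and all $s\in[0,K^{j+1}]$. Here $C_0$ is a large constant depending on $P$.

\begin{prop}\label{invariance}
The sum of $1-\PP(\cE(\ell,\rho))$ over all these pairs $(\ell,\rho)$ is $o_h(1)L^2$.
\end{prop}

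\begin{proof}
Put $r:=\lfloor h^{1/3}\rfloor$ and $j_0:=\rho-\ell$. We use the variables
\[
\xi:=\Xi_{\ell+r},\qquad t:=[T]_{\rho-r},\qquad Y:=Y_\ell,\qquad Y':=X+v_{T-[T]_{\rho+1}}(\Xi).
\]
Note that $Y$ does not depend on $\rho$, and $Y'$ does not depend on $\ell$. For a given value of $G$, put $\Phi(t,\xi):=v_{t-[T]_{\rho+1}}(\xi)-v_t(\Xi_\ell)$. Then
\begin{equation}\label{YY}
Y'-Y=\Phi(t,\xi)+O(K^{j_0+1-r})=-v_{[T]_{\rho+1}}(\Xi_\ell)+O(K^{j_0+1}).
\end{equation}

To avoid boundary effects we use a shifted grid. Let $x_0$ be uniform in $[0,K^{4L})^n$ and independent of everything else, and put $\{y\}_i:=[y+x_0]_i$. In this proof, $x_0$ is tacitly included in every conditioning, and functions may depend on it. With probability $1-o_h(1)$, the points $Y+x_0$ and $Y'+x_0$ are at distance at least $K^{j_0+r/2}$ from the boundaries of the $K$-adic cubes of side $K^{j_0+r}$. Put
\[
y:=\{Y\}_{j_0-r},\quad y':=\{Y'\}_{j_0-r},\quad C:=(G,\{Y\}_{j_0+r}),\quad C':=(G,\{Y'\}_{j_0+2r}).
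\]

\medskip
\noindent{\bf 1. Two approximate independence relations.} Let
\[
I_1:=I(\xi\,;t,y\mid C),\qquad I_2:=I(t\,;\xi,y'\mid C').
\]
Fix $\ell$. The variable $C$ for the index $\rho-2r$ determines $(C,t,y)$ for the index $\rho$. By the chain rule, the sum of $I_1$ over $\rho$ in a residue class modulo $2r$ is at most $H(\xi|\Xi_\ell)\le nr$.

Now fix $\rho$. The variable $C'$ for the index $\ell+3r$ determines $(C',\xi,y')$ for the index $\ell$. So the sum of $I_2$ over $\ell$ in a residue class modulo $3r$ is at most $m(r+1)$.

Altogether $\sum_{\ell,\rho}(I_1+I_2)\lesssim Lr^2$. Apart from $o_h(1)L^2$ pairs $(\ell,\rho)$, we thus have $I_1+I_2\le h^{-1/6}$. We fix such a pair and show that $\PP(\cE(\ell,\rho))=1-o_h(1)$, uniformly.

Let $\alpha$ and $\beta$ be the conditional laws of $\xi$ and $t$ given $C$. We write $\approx$ for equality up to $o_h(1)$ in total variation, and claim that
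\begin{equation}\label{indep}
\law(\xi,t,y,C)\approx\alpha(\xi)\law(t,y,C),\qquad \law(t,\xi,y',C)\approx\beta(t)\law(\xi,y',C).
\end{equation}
Pinsker's inequality gives the first relation, and the analogue of the second with conditioning on $C'$. By \eqref{YY}, with probability $1-o_h(1)$ the variable $C$ agrees with a function of $(G,y')$, and $C'$ agrees with a function of $C$. Hence the second relation holds with some probability kernel depending on $C$ in place of $\beta$. Summing over $\xi$ and $y'$ shows that this kernel may be replaced by $\beta$.

\medskip
\noindent{\bf 2. The commutator.} For $1\le k\le K$, let $B_k$ be the ball of radius $2\sqrt nK^{j_0+k}$ about the origin. For a signed measure $\zeta$ on $\R^n$, let $\zeta^u$ be its translate by $u$, and put
\[
\|\zeta\|:=\sum_{k=1}^K\frac1{|B_k|}\int|\zeta(x+B_k)|\,dx .
\]
This seminorm is translation invariant and at most $K$ times the total variation. If the mass of a probability measure is moved by distances $O(K^{j_0+1-r})$, the resulting difference has seminorm $o_h(1)$.

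Let $\la_C$ and $\la_t$ be the laws of $Y$ given $C$ and given $(C,t)$. Let $\la'_\xi$ be the law of $Y'$ given $(C,\xi)$. By \eqref{indep}, the laws of $Y$ and $Y'$ given $(C,t,\xi)$ are on average $o_h(1)$-close to $\la_t$ and $\la'_\xi$ in our seminorm. So, by \eqref{YY},
\[
D(t,\xi):=\big\|\la_t^{\Phi(t,\xi)}-\la'_\xi\big\|
\]
has expectation $o_h(1)$. By \eqref{indep} again, this remains true if, given $C$, we draw $t$ and $\xi$ independently from $\beta$ and $\alpha$.

Given $C$, draw $t,t',t''$ from $\beta$ and $\xi,\xi'$ from $\alpha$, all independently. Put
\begin{equation}\label{comm}
u:=\Phi(t,\xi)-\Phi(t',\xi)-\Phi(t,\xi')+\Phi(t',\xi')=v_{t-t'}(\xi)-v_{t-t'}(\xi').
\end{equation}
The triangle inequality gives
\begin{align*}
\|\la_t-\la_t^u\|&\le D(t,\xi)+D(t',\xi)+D(t,\xi')+D(t',\xi'),\\
\|\la_{t''}-\la_{t''}^u\|&\le\|\la_t-\la_t^u\|+2D(t,\xi)+2D(t'',\xi).
\end{align*}
Since $\la_C$ is the average of $\la_{t''}$, there is a positive $\ve=o_h(1)$ such that
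\begin{equation}\label{almost}
\EE\,\|\la_C-\la_C^u\|\le\ve .
\end{equation}

\medskip
\noindent{\bf 3. A pointwise version.} Call a value of $\Xi_{\ell+2}$ or of $[T]_{\rho-1}$ \emph{likely} for $C$ if its conditional probability given $C$ is at least $\ve^{1/8}$. Each such value labels a cube. For every choice of two likely time cubes and two likely frequency cubes, select $t,t',\xi,\xi'$ in these cubes, of positive conditional probability, so as to minimize $\|\la_C-\la_C^u\|$. This produces a set $\mathcal U(C)$ of at most $K^{4(n+m)}$ vectors $u$. By \eqref{almost},
\[
\EE\sum_{u\in\mathcal U(C)}\ \sum_{0\le i\le K^{K+2}}\|\la_C-\la_C^{iu}\|\le C_K\,\ve^{1/2}=o_h(1).
\]
Let $\tilde Y$ be the sum of $Y$ and an independent uniform point of $B_k$. Given $C$, it has the density $\gamma(x)=\la_C(x+B_k)/|B_k|$, and
\[
\PP\big(\gamma(\tilde Y+iu)<\tfrac12\gamma(\tilde Y)\mid C\big)\le2\|\la_C-\la_C^{iu}\| .
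\]
The event on the left occurs if $\tilde Y-Y\in\frac12B_k$ and the inequality
\begin{equation}\label{point}
\la_C(Y+iu+2B_k)\ge\tfrac12\la_C(Y+\tfrac12B_k)
\end{equation}
fails. Hence, with probability $1-o_h(1)$, inequality \eqref{point} holds for all $u\in\mathcal U(C)$, $0\le i\le K^{K+2}$ and $1\le k\le K$. The measure $\la_C$ is the normalized restriction of $\la$ to a cube, and this cube contains $Y+B_K$ with probability $1-o_h(1)$. So we may replace $\la_C$ by $\la$ in \eqref{point}.

\medskip
\noindent{\bf 4. Popular values are likely.} The probability that $\Xi_{\ell+2}$ is not likely for $C$ is at most $K^{2n}\ve^{1/8}$. Both $C$ and $\cH_\ell$ are functions of $(\Xi_\ell,X,T)$. By \eqref{heavy}, the probability that some element of $\cH_\ell$ is not likely is therefore $O(K^{5n}\ve^{1/8})=o_h(1)$.

Since $\ell\le\lfloor\rho/2\rfloor\le j_0$, the variable $S_\rho$ determines $G$, and by \eqref{frame} it determines $Y$ up to $O(K^{j_0+1})$. Thus $C$ agrees with a function $\hat C$ of $S_\rho$ with probability $1-o_h(1)$. Consequently $[T]_{\rho-1}$ is likely for $\hat C$ with probability $1-o_h(1)$. Conditioning on $S_\rho$ as above, we see that all elements of $\cH'_\rho$ are likely for $\hat C$, and hence for $C$, with probability $1-o_h(1)$.

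\medskip
Outside the exceptional events of Steps 3 and 4, let $g$ and $e$ be directions arising from $t_1,t_2\in\cH'_\rho$ and $\xi_1,\xi_2\in\cH_\ell$. Put $s_0:=|t_1-t_2|\,|\xi_1-\xi_2|$, so that $K^{j_0-1}\le s_0\lesssim K^{j_0+1}$. The cubes labelled by these points are smaller by a factor of at least $K$ than the corresponding distances. Since $\ell\ge1$, formula \eqref{comm} shows that the associated vector $u\in\mathcal U(C)$ satisfies
\[
u=s_0\big(Q_\Xi(g,e)+O(1/K)\big).
\]
If $j=j_0+k$ and $0\le s\le K^{j+1}$, then $i:=\lfloor s/s_0\rfloor\le K^{K+2}$ and $iu=s\,Q_\Xi(g,e)+O(K^j)$. So \eqref{point} implies \eqref{inv}.
\end{proof}

\section{Proof of Proposition \ref{key}: From invariance to subspaces}

\subsection{The choice of scales and subspaces}

Consider the triples of integers $(a_0,a_1,k)$ with
\[
a_0\ge1,\qquad a_0+K\le a_1\le h-K,\qquad 1\le k\le K .
\]
There are $(\frac12+o(1))h^2K$ of them. For each triple we put $a:=a_0+a_1-k$, and define levels $\ell_0<\ell_1<\dots<\ell_{2N-1}<L$ by
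\[
\ell_{2i}:=a_0+ih,\qquad\ell_{2i+1}:=a_1+ih .
\]
Consecutive levels differ by at least $K$. We write $p'\prec p$ if $p-p'$ is positive and odd. In that case we put $\rho(p',p):=\ell_{p'}+\ell_p-k$, which is at least $2\ell_{p'}$. If $\{p',p\}=\{2i,2i'+1\}$, then $\rho(p',p)=a+(i+i')h$.

In this section, $o(1)$ may also depend on the triple, in which case it denotes a quantity whose absolute value has average $o(1)$ over all triples. For fixed $p'\prec p$ and $k$, the pair $(\ell_{p'},\rho(p',p))$ determines the triple. So Proposition \ref{invariance} gives
\begin{equation}\label{good}
\PP\big(\cE(\ell_{p'},\rho(p',p))\big)=1-o(1).
\end{equation}

A \emph{$\delta$-frame} of a finite list of vectors is a maximal sequence of its members, each at distance at least $\delta$ from the span of its predecessors. We select frames by a fixed greedy rule. Every member of the list is at distance less than $\delta$ from the span of the frame. If the vectors are bounded, then unit vectors in this span are combinations of the frame with coefficients $O_\delta(1)$.

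Let $\eta$ be given by Lemma \ref{graded} for $N$ and the compact set $\{Q_\xi:\xi\in\Sigma\}$. We shall choose small constants $\kappa_0,\eta_0,\kappa_1,\eta_1,\dots$, in this order and independently of $K$ and $h$. With them we define the following random objects.

\begin{itemize}
\item $\cT_\rho\subset\R^m$ is the span of a $\frac12$-frame of the directions of $\cH'_\rho$.
\item $U_p\subset\R^n$ is the span of an $\eta_p$-frame of the directions of $\cH_{\ell_p}$.
\item For $p'\prec p$, take the vectors $Q_\Xi(g,e)$, where $g$ and $e$ run through the frames of $\cT_{\rho(p',p)}$ and $U_{p'}$. Round them to $K^{-1}\Z^n$, and add zeros to obtain $mn$ vectors. We call these the \emph{candidates of level $\ell_{p'}$}. Let $\Delta_p^0$ be the list of all candidates, for all $p'\prec p$.
\item Select candidates $u_1,\dots,u_s$ from $\Delta^0_p$ whose projections to $U_p$ form a $\kappa_p$-frame of the projected list. Put
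\[
A_p:=U_p\cap\{u_1,\dots,u_s\}^\perp,\qquad V_p:=A_p+\spn(u_1,\dots,u_s).
\]
\end{itemize}
Then $\codim A_p=\codim U_p+s$ and $\dim V_p=\dim U_p$.

Every candidate $u$ satisfies $|\pi_{A_p}u|<\kappa_p$, and $A_{p'}\subset U_{p'}$. We choose $\kappa_p$ so small, depending on $\eta$ and on the $\eta_{p'}$ with $p'<p$, that for large $K$ and all $p'\prec p$,
\begin{equation}\label{constraint}
|Q_\Xi(t,e',e)|\le\eta\quad\text{for all unit vectors } t\in\cT_{\rho(p',p)},\ e'\in A_{p'},\ e\in A_p .
\end{equation}
For $e\in U_p$, the quantity $|\pi_{V_p}e|$ controls $|\pi_{A_p}e|$ and all the $|e\cdot u_i|$. Hence $|\pi_{V_p}e|\ge\gamma_p|e|$, where $\gamma_p\in(0,1]$ depends only on $\kappa_p$ and $P$. We choose $\eta_p:=\gamma_p/4$. Then
\begin{equation}\label{transv}
|\pi_{V_p}e|\ge\gamma_p/2\qquad\text{for every direction $e$ of }\cH_{\ell_p}.
\end{equation}

Similarly, $|\pi_{\cT_\rho}g|\ge\frac12$ for every direction $g$ of $\cH'_\rho$. Thus $\cH'_\rho$ meets only $O(K^{\dim\cT_\rho})$ of the $K$-adic cubes of side $K^\rho$. Since the remaining values have conditional probability at most $K^{-m}$,
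\begin{equation}\label{bT}
b_\rho\le\EE\dim\cT_\rho+o(1).
\end{equation}
By \eqref{constraint} and the symmetry of $Q_\Xi$, Lemma \ref{graded} applies to the sequences $(A_{2i})$, $(A_{2i+1})$ and $(\cT_{a+ih})$. Taking expectations and using \eqref{bT}, we get
\begin{equation}\label{applied}
\sum_{i<N}b_{a+ih}\le\frac\tau2\sum_{p<2N}\EE\codim A_p+o(1).
\end{equation}

\subsection{Estimation of the codimension of $A_p$}

For given $\ell<j$ and $k$, put $\rho:=\ell+j-k$, $\ell^*:=\min(\ell+h,L)$ and
\[
G_\ell:=Z(\ell,\rho+1,j+1),\qquad D_\ell:=[Y_\ell]_j,\qquad J(\ell,j,k):=I(\Xi_{\ell^*};D_\ell\mid G_\ell).
\]

\begin{lemma}\label{cost}
For each $p$,
\[
\EE\codim A_p\le c_{\ell_p}+\sum_{p'\prec p}J(\ell_{p'},\ell_p,k)+o(1).
\]
\end{lemma}

\begin{proof}
Put $j:=\ell_p$, and let $\ell$ run through the levels $\ell_{p'}$ with $p'\prec p$. Let $\Delta$ consist of the list $\Delta^0_p$ and of the positions of $u_1,\dots,u_s$ in it. We write $H_\Delta$ and $I_\Delta$ for entropy and information computed conditionally on a given value of $\Delta$.

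\medskip
\noindent{\bf 1. The effect of conditioning on $\Delta$.} We claim that
\begin{equation}\label{cheap}
I(\Delta;D_\ell\mid G_\ell)+I(\Delta;D_\ell\mid G_\ell,\Xi_{\ell^*})=o(1).
\end{equation}
The positions take only $O(1)$ values, so we may replace $\Delta$ by $\Delta_p^0$. This list takes $K^{O(1)}$ values, so $H(\Delta^0_p)=O(1)$.

Suppose that $p$ is odd. Then $\ell$, $\rho$ and $\Delta^0_p$ depend on the triple only through $(a_0,a)$. Different triples with the same $(a_0,a)$ give different values of $j$. By the chain rule, the sum over $j$ of either term in \eqref{cheap} is at most $H(\Delta^0_p)$. There are at most $2h^2$ pairs $(a_0,a)$, so the average over all triples is $O(1/K)$. For even $p$ we fix $(a_1,a)$ instead. This proves \eqref{cheap}.

\medskip
\noindent{\bf 2. Saturation along one candidate.} Fix a position in the list which belongs to the level $\ell$, and let $u$ be the candidate in this position. Let $\epsilon_u=1$ if $|u|\ge\kappa_p$, and $\epsilon_u=0$ otherwise. Put $\Pi_uy:=[\pi_{u^\perp}y]_j$ in the first case and $\Pi_uy:=[y]_j$ in the second. We claim that
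\begin{equation}\label{sat}
\EE\,\big|\epsilon_u-H_\Delta(D_\ell\mid\Pi_uY_\ell,G_\ell)\big|=o(1).
\end{equation}
Let $\la$ be as in \eqref{inv}. Let $R_0\subset R_1$ be the $K$-adic cubes of sides $K^j$ and $K^{j+1}$ which contain $Y_\ell$. For a large constant $C_1$, let $R_1^*$ be the concentric $C_1$-fold dilate of $R_1$, and put
\[
\Theta:=\{y\in R_1^*:\ |\Pi_uy-\Pi_uY_\ell|\le C_1K^j\}.
\]
For given $(G_\ell,\Delta)$, the sets $\Theta$ belonging to different values of $\Pi_uY_\ell$ have bounded overlap. So \eqref{gibbs} gives
\[
H(\Pi_uY_\ell\mid G_\ell,\Delta)\le\EE\log\frac{\la(R_1^*)}{\la(\Theta)}+o(1).
\]
Here $R_1^*$ may be replaced by $R_1$, by Jensen's inequality, because $\la(R^*_1)/\la(R_1)$ has expectation $O(1)$.

We always have $\Theta\supset R_0$. If $\epsilon_u=1$ and $\cE(\ell,\rho)$ occurs, then $\Theta$ contains $\gtrsim K$ disjoint balls of the form appearing on the left in \eqref{inv}. Indeed, rounding the candidate moves their centres by only $O(K^j)$. In that case $\la(\Theta)\gtrsim K\la(R_0)$. Since $H(D_\ell|G_\ell)=\EE\log(\la(R_1)/\la(R_0))$, we deduce from \eqref{good} that
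\[
H(\Pi_uY_\ell\mid G_\ell,\Delta)\le H(D_\ell|G_\ell)-\EE\,\epsilon_u+o(1).
\]
By \eqref{cheap} and the chain rule, $H(D_\ell\mid\Pi_uY_\ell,G_\ell,\Delta)\ge\EE\,\epsilon_u-o(1)$. On the other hand, counting values shows that $H_\Delta(D_\ell\mid\Pi_uY_\ell,G_\ell)\le\epsilon_u+O(1/\ln K)$ for every value of $\Delta$. This proves \eqref{sat}.

\medskip
\noindent{\bf 3. Passing to the level $j$.} Fix a value of $\Delta$, and hence $u_1,\dots,u_s$. For $0\le i\le s$, put
\[
\Pi_iy:=\big[\pi_{\{u_1,\dots,u_i\}^\perp}\,y\big]_j .
\]
Then $\Pi_0y=[y]_j$, and $\Pi_{i-1}y$ essentially determines $\Pi_iy$. We add $j$ to our list of levels, with $G_j:=W_j$ and $D_j:=[Y_j]_j$, and define
\[
\sigma_i(\ell):=H_\Delta(\Pi_{i-1}Y_\ell\mid\Pi_iY_\ell,G_\ell).
\]
The value $\Pi_{u_i}y$ essentially determines $\Pi_iy$. Since $u_i$ is at distance at least $\kappa_p$ from the span of its predecessors, the pair $(\Pi_{i-1}y,\Pi_{u_i}y)$ essentially determines $[y]_j$. So if $\ell$ is the level of the candidate $u_i$, then
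\begin{equation}\label{start}
\sigma_i(\ell)\ge H_\Delta(D_\ell\mid\Pi_{u_i}Y_\ell,G_\ell)-o(1).
\end{equation}

Now let $\ell<j$ be any level in our list, and let $\ell^+:=\min(\ell+h,j)$ be the next one. By \eqref{frame} and $k\ge1$, the pair $(\Xi_{\ell^*},G_\ell)$ determines $Y_{\ell^+}-Y_\ell$ up to $O(K^j)$. It also essentially determines $G_{\ell^+}$, whose time component is coarser than that of $G_\ell$. Therefore
\begin{align*}
\sigma_i(\ell^+)&\ge H_\Delta(\Pi_{i-1}Y_\ell\mid\Pi_iY_\ell,G_\ell,\Xi_{\ell^*})-o(1)\\
&=\sigma_i(\ell)-I_\Delta(\Xi_{\ell^*};\Pi_{i-1}Y_\ell\mid\Pi_iY_\ell,G_\ell)-o(1).
\end{align*}
The information terms are non-negative. By the chain rule, their sum over $i$ is at most $I_\Delta(\Xi_{\ell^*};D_\ell\mid G_\ell)+o(1)$. By \eqref{cheap}, the expectation of this is at most $J(\ell,j,k)+o(1)$.

For each $i$, we iterate the last inequality from the level of $u_i$ up to $j$. We then sum over $i$ and average over $\Delta$. The list has $O(1)$ positions, and $\epsilon_{u_i}=1$, so \eqref{sat} and \eqref{start} yield
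\begin{equation}\label{lower}
H(D_j\mid\Pi_sY_j,W_j,\Delta)\ge\EE\,s-\sum_{p'\prec p}J(\ell_{p'},j,k)-o(1).
\end{equation}

\medskip
\noindent{\bf 4. The uncertainty principle.} Fix a value of $(\Pi_sY_j,W_j,\Delta)$. It determines $\theta:=\theta_j$, the reference point $(x_*,t_*)$, the set $\cH_j$, and the spaces $U_p$ and $V_p$. Let $\Gamma$ be the set of possible values of $D_j-v_{t_*}(\Xi_j)$. It is $K^j$-separated. It lies within $O(K^{j+1})$ of $x_*$, and within $O(K^j)$ of a translate of $V_p$.

Let $\mathcal F$ be the set of children of $\theta$ which contain a point of $\cH_j$. By \eqref{transv}, Lemma \ref{uncert} applies to $\mathcal F$ with $V=V_p$. The other children have total mass at most $K^{-n}M^+_\theta(x_*,t_*)$ at the reference point, and to them we apply the lemma with $V=\R^n$. We obtain
\[
\sum_{z\in\Gamma}M_\theta(z,t_*)\lesssim K^{-\codim U_p}M_\theta^+(x_*,t_*).
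\]
By \eqref{gibbs} and \eqref{ref}, this implies
\[
H(D_j\mid\Pi_sY_j,W_j,\Delta)\le c_j-\EE\codim U_p+o(1).
\]
Comparison with \eqref{lower} proves the lemma, since $\codim A_p=\codim U_p+s$.
\end{proof}

\subsection{Summation over the scales}

It remains to average \eqref{applied} over all triples.

Each $\ell<L$ occurs as one of the levels $\ell_p$ for at most $hK$ triples. Since $c_\ell\ge-o(1)$, the average of $\sum_pc_{\ell_p}$ is at most
\[
(2+o(1))\,h^{-1}\sum_{\ell<L}c_\ell+o(1).
\]

Each $(\ell,j,k)$ occurs as $(\ell_{p'},\ell_p,k)$ for at most one triple and one pair $p'\prec p$. Fix $\ell$ and $k$. The variable $G_\ell$ for the index $j-1$ determines $(G_\ell,D_\ell)$ for the index $j$, and all these variables are functions of $(\Xi_\ell,X,T)$. By the chain rule,
\[
\sum_jJ(\ell,j,k)\le I(\Xi_{\ell^*};X,T\mid\Xi_\ell).
\]
The sum of the right-hand side over $\ell<L$ in a residue class modulo $h$ is at most $I(\Xi_L;X,T)$. So the average of $\sum_p\sum_{p'\prec p}J(\ell_{p'},\ell_p,k)$ is at most $(2+o(1))h^{-1}I(\Xi_L;X,T)$.

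By Lemma \ref{cost} and \eqref{I}, the average of the right-hand side of \eqref{applied} is therefore at most $(\tau+o(1))\,\nu/h+o(1)$.

As for the left-hand side, we have $0\le a<2h$, and $b_\rho=0$ for $\rho\ge Nh$. Hence
\[
\sum_{i<N}b_{a+ih}\ge\sum_{\rho\equiv a\ (\mathrm{mod}\ h)}b_\rho-m .
\]
The residue of $a_0+a_1-k$ is uniformly distributed when $(a_0,a_1)$ runs through $[0,h)^2$. By symmetry in $a_0$ and $a_1$, it is uniformly distributed over our triples up to $o_h(1)$ in total variation. So the average of the left-hand side of \eqref{applied} is at least $h^{-1}\sum_\rho b_\rho-m-o(1)$.

This proves Proposition \ref{key}, and with it Proposition \ref{local} and Theorems \ref{general} and \ref{main}.\qed

\section{Appendix: Two lemmas on systems of quadratic forms}\label{app}

We use the Hilbert--Mumford criterion over $\R$, due to Birkes \cite{Bi}. For our group, it states that if $0$ lies in the closure of the orbit of $Q$, then some one-parameter subgroup which is diagonalizable over $\R$ drives $Q$ to $0$. Thus $Q$ fails to be semistable if and only if there are bases $(e_i)$, $(g_k)$ and real numbers $a_i,b_k$ with $\sum a_i=\sum b_k=0$ such that
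\begin{equation}\label{unstable}
b_k<a_i+a_j\qquad\text{whenever}\quad Q(g_k,e_i,e_j)\ne0 .
\end{equation}

\begin{lemma}\label{HM}
We have $\tau(Q)\ge2m/n$, with equality if and only if $Q$ is semistable.
\end{lemma}

\begin{proof}
The weight $\alpha_i=1$, $\beta_k=2$ gives the inequality. If a weight satisfies $\sum\beta_k>(2m/n)\sum\alpha_i$, then subtracting from $(\alpha_i)$ and $(\beta_k)$ their respective means yields \eqref{unstable}. Conversely, given \eqref{unstable}, put $\alpha_i=C+a_i$ and $\beta_k=2C+b_k+\delta$, with $C$ large and $\delta>0$ small. This is a weight with $\sum\beta_k>(2m/n)\sum\alpha_i$.
\end{proof}

We can now justify the example in the introduction. Order the $e_i$ by increasing $a_i$ and the $g_k$ by decreasing $b_k$. The Gram--Schmidt process then shows that the bases in \eqref{unstable} may be taken orthonormal. Since there are only finitely many patterns of vanishing coefficients, semistability is an open condition.

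Suppose that $Q\neq0$ is invariant under a group which acts orthogonally and irreducibly on both $\R^n$ and $\R^m$. By Schur's lemma, the measure $Q(g_k,e_i,e_j)^2$ on triples $(k,i,j)$ has uniform marginals. Averaging \eqref{unstable} against it gives a contradiction, so $Q$ is semistable. This applies to $\xi\wedge\xi$, with the group $SO(5)$.

\medskip
In the next lemma it is essential that the subspaces need not be nested.

\begin{lemma}\label{graded}
Let $N\ge1$, and let $\mathcal Q$ be a compact set of forms with $\tau(Q)\le\tau$. There is $\eta>0$ with the following property. Let $Q\in\mathcal Q$, and let $A_i,B_i\subset\R^n$ and $T_i\subset\R^m$, $0\le i<N$, be subspaces. Assume that $|Q(t,a,b)|\le\eta$ for all unit vectors $a\in A_i$, $b\in B_j$, $t\in T_{i+j}$ with $i+j<N$. Then
\[
\sum_{i<N}\dim T_i\le\frac\tau2\sum_{i<N}(\codim A_i+\codim B_i).
\]
\end{lemma}

\begin{proof}
By the compactness of $\mathcal Q$ and of the Grassmannians, it suffices to treat $\eta=0$.

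Let $\Lambda:=\R[z]/(z^N)$. Regard $Q$ as a bilinear map $\R^n\times\R^n\to\R^m$, and extend it to a $\Lambda$-bilinear map $\Lambda^n\times\Lambda^n\to\Lambda^m$. Call a pair $(A,B)$ of real subspaces of $\Lambda^n$ \emph{admissible} if $Q(A,B)\subset\bigoplus_lz^lT_l^\perp$. By hypothesis, $(\bigoplus z^iA_i,\bigoplus z^jB_j)$ is admissible. Choose an admissible pair with $\dim A+\dim B$ maximal and, subject to this, with $\dim A$ maximal.

Let $u:=1+z$, which is a unit of $\Lambda$. Since $Q(uA,u^{-1}B)=Q(A,B)$, both pairs
\[
(A+uA,\ B\cap u^{-1}B)\qquad\text{and}\qquad(A\cap uA,\ B+u^{-1}B)
\]
are admissible. Their four dimensions add up to $2(\dim A+\dim B)$, so each pair has maximal total dimension. The choice of $A$ forces $uA=A$, and then $u^{-1}B=B$. Hence $zA\subset A$ and $zB\subset B$.

Let $A'_l$ be the space of coefficients of $z^l$ of the elements of $A\cap z^l\Lambda^n$, and define $B'_l$ in the same way. These spaces increase with $l$, and
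\begin{equation}\label{nested}
\sum_l(\codim A'_l+\codim B'_l)=2nN-\dim A-\dim B\le\sum_l(\codim A_l+\codim B_l).
\end{equation}
Taking lowest order terms shows that $Q(A'_i,B'_j)\perp T_{i+j}$ for $i+j<N$. Since the $A'_i$ increase, we even have $Q(A'_i,B'_j)\perp T'_{i+j}$, where $T'_l:=\sum_{l'\ge l}T_{l'}$.

Any two flags in $\R^n$ admit a common adapted basis. Let $(e_i)$ be such a basis for $(A'_l)$ and $(B'_l)$, and let $(g_k)$ be adapted to $(T'_l)$. Put
\[
a_i:=\#\{l:e_i\notin A'_l\},\qquad b_i:=\#\{l:e_i\notin B'_l\},\qquad\beta_k:=\#\{l:g_k\in T'_l\}.
\]
If $a_i+b_j<\beta_k$, then $e_i\in A'_{a_i}$, $e_j\in B'_{b_j}$ and $g_k\in T'_{a_i+b_j}$, so that $Q(g_k,e_i,e_j)=0$. By symmetry, the same holds if $a_j+b_i<\beta_k$. Therefore $\alpha_i:=(a_i+b_i)/2$ and $\beta_k$ form a weight for $Q$. We conclude that
\[
\sum_l\dim T_l\le\sum_k\beta_k\le\tau\sum_i\alpha_i=\frac\tau2\sum_l(\codim A'_l+\codim B'_l),
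\]
and \eqref{nested} completes the proof.
\end{proof}

\end{document}
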